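# Which Stanley–Reisner surfaces are smoothable?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a triangulated closed surface. We prove that its Stanley–Reisner scheme is smoothable if and only if $K$ is the dual complex of a projective semistable degeneration with numerically trivial canonical class. This is equivalent to a numerical condition on rational surfaces attached to the vertices of $K$. Consequently there are triangulated 2-spheres whose unions of planes are not limits of K3 surfaces, which answers a question of Ciliberto, Lopez and Miranda. In fact only an exponentially small proportion of triangulated spheres are smoothable.

## 1. Introduction

We work over $\mathbb C$ and put $\Lambda=\mathbb C[[t]]$. Let $K$ be a simplicial complex with $N+1$ vertices that triangulates a closed connected surface. Its Stanley–Reisner scheme $\mathbb P(K)\subset\mathbb P^N$ is the union of the coordinate planes spanned by the triangles of $K$.

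Altmann and Christophersen [AC] studied these schemes because their smoothings, when they exist, are K3, Enriques, abelian or bielliptic surfaces. Ciliberto, Lopez and Miranda [CLM, Introduction] had asked in 1993 whether every such spherical configuration of planes is a degeneration of a K3 surface. We determine exactly when $\mathbb P(K)$ is smoothable.

A *Looijenga pair* $(Y,D)$ is a smooth projective rational surface with an anticanonical cycle $D=D_1+\dots+D_n$ of smooth rational curves. Throughout, $n\ge3$.

**Definition.** A *polarized Kulikov structure* on $K$ assigns to each vertex $v$ a Looijenga pair $(Y_v,D_v)$ and an ample $\mathbb Q$-divisor $A_v$ on $Y_v$. The components $D_{vw}$ of $D_v$ are indexed, in cyclic order, by the neighbours $w$ of $v$. For each edge $vw$ we require
$$D_{vw}^2+D_{wv}^2=-2,\qquad A_v\cdot D_{vw}=A_w\cdot D_{wv}.$$

**Theorem A.** *The following are equivalent.*

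1. *$\mathbb P(K)$ is a flat limit of smooth surfaces in $\mathbb P^N$.*
2. *$\mathbb P(K)$ has a formal smoothing as an abstract scheme, with no polarization required.*
3. *$K$ has a polarized Kulikov structure.*
4. *$K$ is the dual complex of the special fibre of a flat projective family over $\Lambda$ with regular total space, reduced simple normal crossing special fibre, and numerically trivial canonical class.*

Condition (2) holds whenever $\mathbb P(K)$ has a complex analytic smoothing.

**Corollary B.** *Call a vertex of valency 5, together with two neighbours of valency 3, a bad triple.*

1. *If $\mathbb P(K)$ is smoothable, then $\chi(K)\ge 0$ and $K$ has at most $12\chi(K)$ pairwise disjoint bad triples.*
2. *For every $n\ge90$ there is a triangulated 2-sphere with $n$ vertices whose Stanley–Reisner scheme is not smoothable.*
3. *Among triangulated 2-spheres with $n$ vertices, the smoothable proportion tends to zero exponentially in $n$.*
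4. *If all valencies are at most 6, then $\mathbb P(K)$ is smoothable.*

In the non-smoothable examples every singular point is smoothable. The usual local-to-global obstruction groups $H^1(\mathcal T^1)$ and $H^2(\mathcal T^0)$ also vanish [AC, Theorems 5.2 and 5.5].

The main step is local. Let $V_n\subset\mathbb A^n$ be the *$n$-vertex*, the union of the $(y_i,y_{i+1})$-planes for $i\in\mathbb Z/n$. Let $\mathcal O=\mathbb C[[y,t]]/J$ be a smoothing of its completed local ring at the origin. We say that $\mathcal O$ has *type* $(\ell_i,d_i)_i$, where $\ell_i\ge1$, if for each $i$
$$xx'\equiv t^{\ell_i}\,y_i^{-d_i}\,u \pmod{t^{\ell_i+1}}\quad\text{in }\mathcal O[1/y_i] \tag{1}$$
for some unit $u\in\mathcal O$ and some $x,x'\in\mathcal O[1/y_i]$ congruent to $y_{i-1},y_{i+1}$ modulo $t$.

**Theorem C.** *If $V_n$ has a smoothing of type $(\ell_i,d_i)_i$, then there are a Looijenga pair $(Y,D)$ and an ample $\mathbb Q$-divisor $A$ with $D_i^2=d_i$ and $A\cdot D_i=\ell_i$ for all $i$.*

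### Previous results

Smoothings were known for special spheres [CLM, CMT] and for tori with all valencies 6 [Ch]. For tori there is also the general theory of degenerating abelian varieties [Mu, Al]. Altmann and Christophersen described the versal base space when all valencies are at most 6.

The strongest earlier results come from mirror symmetry.

- Gross and Siebert [GS1] construct smoothings from suitable integral affine data.
- Gross, Hacking and Keel [GHK1] construct a smoothing of $V_n$ from any Looijenga pair. Theorem C is a numerical converse.
- Intrinsic mirror symmetry [GS2] produces a deformation of $\mathbb P(K)$ from a degeneration with dual complex $K$. For spheres, (4)⇒(1) is the direction pursued in the unpublished work [GHKS].
- Alexeev, Argüz and Bousseau [AAB1, AAB2] use punctured Gromov–Witten theory to construct polarized log Calabi–Yau mirrors of open Kulikov degenerations, which arise by resolving smoothings of degenerate cusps.

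For spheres, (3)⇔(4) is essentially contained in [Fr, FS].

### What is new

The main new statement is (2)⇒(3): every smoothing forces the existence of a mirror degeneration with dual complex exactly $K$. To my knowledge, neither a necessary and sufficient criterion nor a non-smoothable triangulated 2-sphere was known.

Both directions use one gluing result, Proposition 3.2, which develops the method of [AC, Theorem 6.4]. Applied to $K$, it gives a short proof of (3)⇒(1). Applied to the dual complex of a crepant model of a smoothing of $V_n$, it gives Theorem C. The idea of taking the mirror of this crepant model is that of [AAB1, AAB2]. We construct the mirror directly and identify its boundary invariants with the type (1).

## 2. Preliminaries

A flat formal deformation of a surface over $\Lambda$ is a *smoothing* if its Jacobian ideal, the second Fitting ideal of the relative differentials, contains a power of $t$. For a projective family this says that the generic fibre is smooth.

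After blowing up some nodes of $D$, any Looijenga pair is obtained from a toric pair by blowing up smooth points of the boundary [GHK2, §1]. The number of the latter blow-ups is the *charge*
$$Q(Y,D)=12-\sum_i(3+D_i^2).$$
Thus $Q\ge0$, with equality exactly for toric pairs. If $K$ has $f_j$ faces of dimension $j$, a polarized Kulikov structure satisfies the familiar identity
$$\sum_vQ(Y_v,D_v)=12f_0-4f_1=12\chi(K).\tag{2}$$

**Lemma 2.1.** *Let $Y$ be a smooth connected projective surface and $D$ a reduced normal crossing curve containing a cycle $D'$ of smooth rational curves. If $(K_Y+D)\cdot A=0$ for an ample $A$, then $Y$ is rational, $D=D'$ and $K_Y+D\sim0$.*

*Proof.* Since $K_Y\cdot A<0$, the surface is birationally ruled. If it were irrational, $D'$ would lie in a fibre of the ruling, but fibres are trees. So $Y$ is rational and $h^0(K_Y+D')=h^0(\omega_{D'})=1$. The effective divisors $K_Y+D'$ and $D-D'$ have total $A$-degree zero, so both vanish. ∎

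**Proposition 2.2** (from [GHK1]). *Let $(Y,D)$ be a Looijenga pair and $A$ an ample divisor. The affine scheme $V_n$ has a formal smoothing whose restriction to each open set $\{y_i\ne0\}$ is isomorphic, as a deformation, to*
$$y_{i-1}y_{i+1}=t^{A\cdot D_i}y_i^{-D_i^2}.$$

*Proof.* Choose a rational polyhedral cone containing the effective curve classes, with $A$ positive on its nonzero elements. Let $P$ be its monoid of lattice points, and let $\widehat R$ be the completion of $\mathbb C[P]$ at the maximal monomial ideal $\mathfrak m$.

By [GHK1, Theorem 0.1, §2 and Definition 4.2], there is a flat formal deformation of $V_n$ over $\widehat R$ with two properties.

- Its Jacobian ideal contains a nonzero element $g\in\widehat R$.
- On $\{y_i\neq0\}$ it has the equation $X_{i-1}X_{i+1}=z^{[D_i]}X_i^{-D_i^2}f_i$, where $X_j\equiv y_j$ and $f_i\equiv1$ modulo $\mathfrak m$.

Substitute $z^\beta\mapsto t^{A\cdot\beta}\exp\langle s,\beta\rangle$, where $s$ is a formal variable in $\operatorname{Pic}(Y)\otimes\mathbb C$. This sends $g$ to a nonzero power series $G(t,s)$. Its lowest homogeneous part shows that $G(t,t\xi)\ne0$ for general $\xi$. Pull the family back along the arc $s=t\xi$, and absorb the unit congruent to $1$ into $X_{i-1}$. ∎

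## 3. Gluing

In this section $K$ is a triangulated compact connected surface, possibly with boundary. Put $X=\mathbb P(K)$ and $\partial X=\mathbb P(\partial K)$. For a face $f$, let $U_f=\{\prod_{u\in f}x_u\neq0\}$. The sets $U_v$ form an affine cover with nerve $K$. We consider formal deformations of triples $(U,\,U\cap\partial X,\,\mathcal O(1))$, with the boundary deforming flatly.

*Edge data* consist of integers $\ell_e>0$ and $d_{vw},d_{wv}$, with $d_{vw}+d_{wv}=-2$, for each interior edge $e=vw$. If $vwp$ and $vwq$ are the triangles containing $e$, let $M_e$ be the deformation of $U_e$ with homogeneous equation
$$x_px_q=t^{\ell_e}\,x_w^{-d_{vw}}x_v^{-d_{wv}}.\tag{3}$$
For a boundary edge let $M_e$ be the trivial deformation.

A *vertex model* at $v$ is a deformation $\mathcal U_v$ of $U_v$ whose restriction to $U_e$ is isomorphic to $M_e$ for every edge $e\ni v$. Its line bundle is taken to be free on $x_v$.

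**Lemma 3.1.** *Suppose $\partial K\ne\emptyset$ or $H^1(K,\mathbb R)=0$. Let $\mu$ be an antisymmetric complex function on oriented edges that vanishes on boundary edges. Suppose that, for every oriented edge $vw$ and every vertex $v$ respectively,*
$$d_{vw}\,\mu(v,w)+\sum_{p:\ vwp\in K}\mu(v,p)=0,\qquad \sum_w\ell_{vw}\,\mu(v,w)=0.\tag{4}$$
*Then $\mu=0$.*

*Proof.* By the first equation, $\mu$ vanishes on any triangle with a boundary edge. The same equation propagates vanishing from a triangle to the adjacent triangles. This settles the case $\partial K\neq\emptyset$.

Suppose $K$ is closed, and let $\delta$ be the simplicial coboundary. Subtracting the first equation for $vw$ from that for $wv$ gives
$$\delta\mu(v,w,p)+\delta\mu(v,w,q)=0.$$
This says $\delta^*\delta\mu=0$ for the standard inner products. So $\delta\mu=0$, and $\mu=\delta h$ for a function $h$ on the vertices. The second equation says that $h$ is harmonic for the positive weights $\ell_e$. By the maximum principle $h$ is constant. ∎

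**Proposition 3.2.** *Suppose $\partial K\ne\emptyset$ or $H^1(K,\mathbb R)=0$. Given edge data and vertex models, there is a projective deformation of $(X,\partial X,\mathcal O(1))$ over $\Lambda$ whose formal restriction to each $U_v$ is the base change of $\mathcal U_v$ by an automorphism of $\Lambda$.*

*Proof.* Let $S_u$ be the union of the planes on which $x_u$ is not identically zero, and put
$$\mathcal E=\bigoplus_u\mathcal O_{S_u}\cdot x_u\partial_u .$$
Closed stars are contractible, so $H^2(X,\mathcal E)=0$ by Hochster's formula [AC, Theorems 2.2 and 6.1].

For an interior edge $e=vw$, the double curve of $U_e$ has coordinate ring $\mathbb C[z_e^{\pm1}]$, where $z_e=x_w/x_v$. Define $\rho_e:\mathcal E(U_e)\to\mathbb C[z_e^{\pm1}]$ by
$$\rho_e\Big(\sum_u\lambda_ux_u\partial_u\Big)=\big(\lambda_p+\lambda_q+d_{vw}\lambda_w+d_{wv}\lambda_v\big)\big|_{x_p=x_q=0}.$$

The identifications with $M_e$ give transition isomorphisms $\phi_{vw}$ between the vertex models. Suppose they satisfy the cocycle condition modulo $t^m$, as they do for $m=1$. On a triple overlap, which is a torus, the failure modulo $t^{m+1}$ has the form $1+t^m\gamma$. Here $\gamma$ is a Čech 2-cochain of $\mathcal E$, and it is a cocycle because there are no quadruple overlaps. Hence there is a 1-cochain $(\theta_e)$ such that changing each $\phi_e$ by $1+t^m\theta_e$ removes the failure. We may add any coboundary to $\theta$.

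We must realize this change by isomorphisms of the full formal models. Two operations are available.

**(a)** *If $\rho_e(\theta_e)=0$, then $1+t^m\theta_e$ lifts to an automorphism of $M_e$.* Lift the coefficients $\lambda_u$ to $M_e$. The sum defining $\rho_e$ then lies in the ideal $(t,\,x_p/x_v,\,x_q/x_v)$. Changing $\lambda_p$ by multiples of $t$ and $x_q/x_v$, or $\lambda_q$ by multiples of $x_p/x_v$, does not change $\theta_e$. So we may make the sum zero, and then $x_u\mapsto x_u\exp(t^m\lambda_u)$ preserves (3). For a boundary edge this formula works for every $\theta_e$ and preserves the boundary.

**(b)** *We may base change $\mathcal U_v$ by $t\mapsto t(1+c_vt^m)$, with $c_v\in\mathbb C$.* This does not change $\mathcal U_v$ modulo $t^{m+1}$. It multiplies the right side of (3) by $(1+c_vt^m)^{\ell_e}$, which we absorb into $x_p$. Up to a common choice of sign, the effect on $\phi_{vw}$ modulo $t^{m+1}$ is $1+t^m\ell_e(c_v-c_w)x_p\partial_p$.

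It therefore suffices to prove that the following map is surjective, where each interior edge has been given an orientation:
$$\bigoplus_v\big(\mathcal E(U_v)\oplus\mathbb C\big)\to\bigoplus_{e\text{ interior}}\mathbb C[z_e^{\pm1}],\qquad(\eta,c)\mapsto\big(\rho_e(\eta_v-\eta_w)+\ell_e(c_v-c_w)\big)_{e=vw}.$$

For $j>0$, the element $\eta_v=(x_w/x_v)^jx_p\partial_p$ maps to $z_e^j$ on $e$ and to zero on all other edges. Negative powers come from $w$ in the same way.

For the constants, use the elements $\eta_v=x_w\partial_w$ and $c_v=1$. A linear functional on the constants that annihilates their images is a function $\mu$ satisfying (4). It is zero by Lemma 3.1, so the map is surjective.

The successive corrections converge $t$-adically and give a formal deformation with an ample line bundle. Grothendieck's existence theorem algebraizes it. ∎

## 4. Proof of (3)⇒(1)

Scale the $A_v$ so that they are all integral, and put $\ell_{vw}=A_v\cdot D_{vw}$ and $d_{vw}=D_{vw}^2$. By (2), $\chi(K)\ge0$.

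If $\chi(K)>0$, then $H^1(K,\mathbb R)=0$. Proposition 2.2 provides vertex models that are smoothings, and Proposition 3.2 glues them.

If $\chi(K)=0$, every $Y_v$ is toric. Let $\varphi_v$ be the convex piecewise linear function of $A_v$ on the fan of $Y_v$. As vertex model, take the completion of Mumford's degeneration of a torus,
$$\operatorname{Spec}\mathbb C\big[\{(m,k)\in\mathbb Z^2\times\mathbb Z:k\ge\varphi_v(m)\}\big].$$
Its monomial coordinates satisfy (3) exactly. The transition maps are then the usual changes of affine coordinates in projective space, so the cocycle condition already holds.

In both cases we obtain a smoothing of $(X,\mathcal O(1))$. Since $H^1(X,\mathcal O(1))=0$ [AC, Theorem 2.2], the sections $x_v$ extend and embed the family in $\mathbb P^N_\Lambda$. ∎

The implication (1)⇒(2) is immediate.

## 5. Proof of Theorem C

### Step 1. Reduction to an algebraic smoothing

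Consider the following conditions on lifts of the equations of $V_n$: the relations among the equations lift, a given power of $t$ lies in the Jacobian ideal, and (1) holds for all $i$. After clearing powers of the $y_i$, they form a finite system of polynomial equations over $\mathbb C[y,t]$ in finitely many unknown power series. By Artin approximation [Ar], this system has a solution in algebraic power series.

We may therefore assume given a flat morphism $\mathcal X\to T$ from an affine threefold to a smooth curve with local parameter $t$. Its special fibre $(X,o)$ is an étale neighbourhood of the origin in $V_n$, its other fibres are smooth, and it has the given type. We shrink $\mathcal X$ around $o$ freely and continue to speak of the planes and axes of $X$.

A finite base change multiplies all $\ell_i$ by the same integer and preserves the $d_i$. It does not affect the statement to be proved.

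### Step 2. A crepant model

**Lemma 5.1.** *After a finite base change there is a projective birational morphism $\pi:\mathcal Z\to\mathcal X$, with $\mathcal Z$ normal with isolated singularities and $K_{\mathcal Z}=\pi^*K_{\mathcal X}$, such that:*

- *(a) The special fibre $Z$ is reduced. Near its double curves, $\mathcal Z$ is smooth and $Z$ has simple normal crossings. Elsewhere $Z$ has at worst Du Val singularities.*
- *(b) The dual complex $B$ of $Z$ is a simplicial complex. A vertex that lies in one triangle lies in at least two.*

*Proof.* The surface $X$ is Gorenstein and semi-log-canonical, so $(\mathcal X,X)$ is log canonical by inversion of adjunction [Ko, Theorem 4.9]. As $X$ is Cartier with smooth complement, $\mathcal X$ is canonical. The same holds after base change.

Take a projective semistable resolution after base change [KKMS], and run the minimal model program over $\mathcal X$ [KM, Chapter 7]. The result $\mathcal Z$ is $\mathbb Q$-factorial and terminal, $Z$ is reduced, and $(\mathcal Z,Z)$ is dlt. The divisor $K_{\mathcal Z}-\pi^*K_{\mathcal X}$ is effective, exceptional and $\pi$-nef, hence zero. So $\mathcal Z$ is Gorenstein, and every component of $Z$ is Cartier by [Ka, Lemma 5.1].

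By [Ko, Theorem 4.16], the strata of $Z$ are normal and the pair has simple normal crossings at their generic points. The scheme-theoretic intersection of two components is Cohen–Macaulay and generically reduced, so it is a smooth curve. It is cut out by two equations, so $\mathcal Z$ is smooth along it and the two components are transverse. Elsewhere the components are Gorenstein and log terminal. This proves (a).

Now make the base change $t=s^3$. The local equations become $\alpha\beta\gamma=s^3$ at triple points and $\alpha\beta=s^3$ along double curves. Blow up the triple points, and then the strict transforms of the double curves. This modification is crepant and restores (a). It cuts every edge of the dual complex into three, and replaces every triangle by the cone over its nine boundary edges. This gives (b). ∎

### Step 3. The dual complex

Being crepant, $\pi$ is an isomorphism over the smooth locus of $\mathcal X$, in particular away from the axes.

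Fix $i$ and write $\ell=\ell_i$. By (1), $\mathcal X$ has an $A_{\ell-1}$ singularity at the generic point of the $i$-th axis, and there $\pi$ is the minimal resolution. We obtain a chain of components
$$R_0,R_1,\dots,R_\ell .$$
Here $R_0$ and $R_\ell$ are the strict transforms of the $(y_{i-1},y_i)$-plane and the $(y_i,y_{i+1})$-plane. The others are ruled over the axis. Each double curve $C_j=R_{j-1}\cap R_j$ maps isomorphically onto the axis.

After shrinking, every component or double curve not arising in this way maps to $o$, as does every triple point. We replace each component $S$ by its minimal resolution and write $D_S$ for the union of its double curves.

By adjunction, $K_S+D_S$ has degree zero on every compact curve. In particular, a compact double curve through a triple point is rational and contains exactly two triple points.

*For each $j$, the curve $D_{R_j}$ is a chain whose two end curves are its only noncompact components.* Consider first $R_0$; the case of $R_\ell$ is the same. The pair is crepant over the plane with its two axes. So it is obtained by successive blow-ups of boundary points, and the boundary remains a chain.

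Now let $0<j<\ell$. By induction $C_j$ contains a triple point. Follow the double curves of $R_j$ from that point. The resulting chain must end on a noncompact curve. That curve is $C_{j+1}$, because $C_j$ has only one point over $o$. Any other connected component of $D_{R_j}$ would have arithmetic genus one and lie in a fibre of the ruling, which is impossible.

By Lemma 2.1, a compact component containing a triple point is a Looijenga pair. Since $Z$ is connected, this applies successively to all compact components.

Thus $B$ is a connected triangulated surface with boundary. Its interior vertices are the compact components. Its boundary is one cycle, made of $n$ *sides* of lengths $\ell_1,\dots,\ell_n$. The sides meet at $n$ *corners*, which correspond to the planes of $X$.

### Step 4. Fans along the boundary

Let $R$ be a boundary vertex of $B$, with chain $D_R=F_0+F_1+\dots+F_{r+1}$. By Lemma 5.1(b), $r\ge1$.

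A curve of $R$ over $o$ that is not in $D_R$ has negative self-intersection. By adjunction it is either a $(-2)$-curve disjoint from $D_R$, or a $(-1)$-curve meeting $D_R$ once transversally. If such curves exist, then by connectedness of the fibre one of them meets $F_1\cup\dots\cup F_r$. Contract it and repeat.

We reach a surface $\bar R$ whose fibre over $o$ is the chain $\bar F_1\cup\dots\cup\bar F_r$. The contraction is an isomorphism near $F_0$ and $F_{r+1}$, and
$$F_k^2=\bar F_k^2-m_k\quad\text{with } m_k\ge0,\qquad 1\le k\le r.$$

Near the fibre over $o$, the surface $\bar R$ is obtained by blowing up nodes of the boundary. One starts either from a plane with its axes, or from a $\mathbb P^1$-bundle with two disjoint sections and a fibre. So $\bar R$ is described there by a smooth fan with primitive vectors $u_0,\dots,u_{r+1}$, where
$$u_{k-1}+u_{k+1}=-\bar F_k^2\,u_k.$$
At a corner, the support of the fan is the quadrant spanned by the basis $u_0,u_{r+1}$. Otherwise it is a half-plane, and $u_{r+1}=-u_0$.

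We lay out the fans of the $i$-th side in $\mathbb Z^2$. Let $R_{j-1}R_jT_j$ be the triangle on the boundary edge $R_{j-1}R_j$. Put $R_j$ at $(j,0)$, and let the other boundary edge at $R_0$ have direction $(0,1)$. The fan of $R_0$ places $T_1$. The position of $T_1$ determines the position of the fan of $R_1$, which places $T_2$, and so on. We get $T_j=(k_j,1)$ for integers $k_j$. The other boundary edge at $R_\ell$ gets direction $(a,1)$ for an integer $a$.

**Lemma 5.2.** $a=-d_i$.

*Proof.* Take $x$ as in (1). Over the generic point of the axis, $\operatorname{div}x=\sum_jjR_j$. Put $\xi_j=(x/t^j)|_{R_j}$. Then
$$\xi_0=y_{i-1},\qquad \xi_\ell=u\,y_i^{-d_i}y_{i+1}^{-1}.$$
For $0<j<\ell$, the divisor of $\xi_j$ on the generic fibre of the ruling is $C_{j+1}-C_j$. Hence, near the fibre over $o$, each $\xi_j$ is a unit times a toric character of $\bar R_j$. We claim that this character is always the first coordinate function on $\mathbb Z^2$. This is clear for $j=0$.

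At the triple point $R_{j-1}\cap R_j\cap T_j$, choose local equations $\alpha,\beta,\gamma$ of the three components with $t=\alpha\beta\gamma$. Write $x=\alpha^{j-1}\beta^jf$. Then $f$ is a unit at the generic point of $C_j$. Let $\kappa$ be the order of $f|_{C_j}$ at the triple point. We have
$$\xi_{j-1}=\beta\gamma^{1-j}f,\qquad\xi_j=\alpha^{-1}\gamma^{-j}f.$$

The character of $\xi_{j-1}$ therefore takes the value $\kappa-j+1$ on $T_j-R_{j-1}=(k_j-j+1,1)$. By induction $\kappa=k_j$. The character of $\xi_j$ then takes the value $-1$ on $(-1,0)$ and the value $k_j-j$ on $(k_j-j,1)$. This proves the claim.

On $R_\ell$ the first coordinate function is the character $y_i^{a}y_{i+1}^{-1}$. Comparing with $\xi_\ell$ gives $a=-d_i$. ∎

### Step 5. Smoothing $\mathbb P(B)$

Let $H$ be a sufficiently divisible $\pi$-ample divisor. An interior edge of $B$ is a compact double curve. As edge data we take its $H$-degree and its two self-intersection numbers, which sum to $-2$ by the triple point formula.

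Let $S$ be an interior vertex. Subtracting from $H|_S$ a small divisor supported on the exceptional curves over the Du Val points gives an ample divisor with the same degrees on $D_S$. By the divisibility of $H$ we may take it to be integral. Proposition 2.2 gives a vertex model that is a smoothing.

Now let $R$ be a boundary vertex, with $u_k,m_k$ as in Step 4. Put $\lambda_k=H\cdot F_k$ for $1\le k\le r$, and let $\Sigma$ be the support of the fan. Define $\varphi=(\varphi_1,\dots,\varphi_r)$ on $\Sigma$ by
$$\varphi_k(m)=\max(0,\pm\det(u_k,m)),$$
with the sign chosen so that $\varphi_k(u_{k+1})=1$. Since $\Sigma$ lies in a half-plane, $\varphi_k$ bends only along the ray of $u_k$. Form the toric variety
$$W=\operatorname{Spec}\mathbb C\big[\{(m,b):m\in\Sigma\cap\mathbb Z^2,\ b\in\varphi(m)+\mathbb N^r\}\big].$$

Let $s_1,\dots,s_r$ be the monomials of the basis of $\mathbb N^r$. We call the monomial of $(m,\varphi(m))$ *the monomial over $m$*, and write $w_k$ for the monomial over $u_k$. The monomials with $m$ in the interior of $\Sigma$ span an ideal, which defines a subscheme $\partial W$. The monomial basis gives the following facts.

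- Both $W$ and $\partial W$ are flat over $\operatorname{Spec}\mathbb C[s]$. Their fibres over $0$ are the chart $U_R$ of $\mathbb P(B)$ and its boundary.
- For $1\le k\le r$, the open set $\{w_k\ne0\}$ is the smooth hypersurface $w_{k-1}w_{k+1}=s_kw_k^{-\bar F_k^2}$ in the variables $w_{k-1},w_k^{\pm1},w_{k+1},s$.
- The open set $\{w_0\neq0\}$ is $\operatorname{Spec}\mathbb C[w_0^{\pm1},w_1,s]$, with boundary $w_1=0$. The set $\{w_{r+1}\ne0\}$ is similar.
- The open set where all $s_k\ne0$ is the smooth variety $\operatorname{Spec}\mathbb C[\Sigma\cap\mathbb Z^2]\times\mathbb G_m^r$.

For general nonzero constants $c_k$, impose on $W\times\mathbb A^1_t$ and $\partial W\times\mathbb A^1_t$ the equations
$$s_k=t^{\lambda_k}\,(w_k^{m_k}+c_kt),\qquad1\le k\le r,\tag{5}$$
and complete along $t=0$. These equations lift a regular sequence, so they define a flat deformation $\mathcal U_R$ with flat boundary.

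On $\{w_k\neq0\}$ we can solve (5) $t$-adically for $s$. For $1\le k\le r$ the remaining equation is
$$w_{k-1}w_{k+1}=t^{\lambda_k}w_k^{-F_k^2}\,(1+c_ktw_k^{-m_k}),$$
which is isomorphic to (3). For $k=0$ and $k=r+1$ we get the trivial deformation. So $\mathcal U_R$ is a vertex model.

It is also a smoothing. Over $\mathbb C(t)$, a solution of (5) with $s_k=0$ has $w_k\ne0$. So all solutions lie in the smooth locus of $W$. There they form the fibre over $c$ of the morphism with components $(s_kt^{-\lambda_k}-w_k^{m_k})/t$. This fibre is smooth for general $c$, by generic smoothness.

On the boundary, $w_1=\dots=w_r=0$, so each $s_k$ is a nonzero element of $\Lambda$. At a corner, the boundary of $\mathcal U_R$ is $w_0w_{r+1}=0$. At any other boundary vertex it is $w_0w_{r+1}=\epsilon$ for a nonzero $\epsilon\in t\Lambda$.

### Step 6. The generic fibre

Proposition 3.2 now gives a projective deformation $(\mathcal Y,\mathcal D,\mathcal O(1))$ of $(\mathbb P(B),\mathbb P(\partial B),\mathcal O(1))$. Let $(Y,D,A)$ be its geometric generic fibre. The algebraic closure of $\mathbb C((t))$ is isomorphic to $\mathbb C$, so we regard $Y$ as a smooth connected complex projective surface.

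The nodes of $\mathbb P(\partial B)$ at the corners persist, and all others are smoothed. So $\mathcal D=\bigcup_i\mathcal D_i$, where $\mathcal D_i$ smooths a chain of $\ell_i$ lines. Hence $D=\sum D_i$ is a cycle of $n$ smooth rational curves, and $A\cdot D_i=\ell_i$.

In terms of the face numbers of $B$, the Hilbert polynomial is $f_0+f_1(m-1)+f_2\binom{m-1}2$. Comparing its linear term with Riemann–Roch gives
$$-K_Y\cdot A=2f_1-3f_2=\sum_i\ell_i=D\cdot A .$$
By Lemma 2.1, $(Y,D)$ is a Looijenga pair.

It remains to compute $D_i^2$. We use the coordinates of Step 4. Let $\mathcal N$ be the conormal sheaf of $\mathcal D_i$ in $\mathcal Y$. In the model at $R_j$, let $\eta_j$ be the monomial over $(0,1)$ if $j<\ell$, and over $(a,1)$ if $j=\ell$. Where the $s_k$ are invertible, $\eta_j$ is an equation of the relevant component of $\partial W$. So $\eta_j$ freely generates $\mathcal N[1/t]$ on that chart.

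On the overlap of the charts at $R_{j-1}$ and $R_j$, the sheaf $\mathcal N$ is free. Put $\zeta=x_{R_j}/x_{R_{j-1}}$. In either chart, a monomial with exponent $(b,1)$ is a nonzero constant of $\mathbb C((t))$ times a generator of $\mathcal N$ that reduces modulo $t$ to
$$\zeta^{\,b-k_j+j}\,x_{T_j}/x_{R_j}.$$
The gluing maps are the identity modulo $t$. We can therefore rescale the $\eta_j$ successively by constants so that each $\eta_j/\eta_{j-1}$ is a unit. Its reduction is $1$ for $j<\ell$ and $\zeta^a$ for $j=\ell$.

The rescaled $\eta_j$ generate a line bundle on $\mathcal D_i$ that agrees with $\mathcal N$ on the generic fibre. On the special fibre it has degree $0$ on each line except the last. On the last line $\eta_{\ell-1}=\zeta^{-a}\eta_\ell$, and $\zeta^{-1}$ is the local coordinate at the vertex $R_\ell$, so the degree is $a$.

Thus $D_i^2=-a$, which equals $d_i$ by Lemma 5.2. This proves Theorem C. ∎

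## 6. Proof of (2)⇒(3)

Take a formal smoothing of $\mathbb P(K)$. Let $e=vw$ be an edge with adjacent triangles $vwp,vwq$, and put $z=x_w/x_v$.

Let $\ell=\ell_e$ be the largest integer such that, over $U_e$, the functions $x_p/x_v$ and $x_q/x_v$ have lifts $x,x'$ with $xx'\in(t^\ell)$. Such lifts trivialize the deformation modulo $t^\ell$. Since a power of $t$ lies in the Jacobian ideal, a largest $\ell$ exists. Dividing by a lift of $z$ shows that it does not depend on the orientation of $e$.

Write
$$xx'\equiv t^\ell\big(g(z)+xh_1+x'h_2\big)\pmod{t^{\ell+1}},$$
where $g$ is a Laurent polynomial. Replacing $x,x'$ by $x-t^\ell h_2$ and $x'-t^\ell h_1$ gives $xx'\equiv t^\ell g(z)$. By maximality $g\ne0$.

Let $\operatorname{ord}g$ and $\deg g$ be the lowest and highest exponents of $g$. The induced smoothings at $v$ and $w$ satisfy (1) along $e$ with
$$d_{vw}=-\operatorname{ord}g,\qquad d_{wv}=\deg g-2.$$
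Theorem C gives Looijenga pairs $(Y_v,D_v)$ and ample $\mathbb Q$-divisors $A_v$ with
$$A_v\cdot D_{vw}=\ell_e,\qquad D_{vw}^2+D_{wv}^2=-2+m_e,\qquad m_e=\deg g-\operatorname{ord}g\ge0 .$$

We remove the excess $m_e$ as follows. Choose distinct integers $h_v$. For each edge with $h_v<h_w$, blow up $m_e$ distinct points of $D_{vw}\subset Y_v$ that are not nodes. The new pairs $(Y_v',D'_v)$ have self-intersection numbers satisfying $d'_{vw}+d'_{wv}=-2$. Denoting the pullback of $A_v$ by the same letter, put
$$A_v'=A_v+\varepsilon\sum_w(h_w-h_v)D'_{vw}.$$

The sum is positive on every exceptional curve, so $A'_v$ is ample for small rational $\varepsilon>0$. Moreover
$$A'_v\cdot D'_{vw}=\ell_e+\varepsilon\big(h_p+h_q+d'_{vw}h_w+d'_{wv}h_v\big),$$
which is symmetric in $v$ and $w$. This is a polarized Kulikov structure. ∎

## 7. Proof of (3)⇔(4)

Assume (4). By adjunction and Lemma 2.1, the components of the special fibre, with their double curves, are Looijenga pairs. The triple point formula and the restrictions of an ample divisor give (3).

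For the converse we follow the method of [Fr, FS, KN]. Scale the $A_v$ so that they are integral.

If $\chi(K)=0$, all $Y_v$ are toric and Mumford's construction [Mu] applies. The fans give integral affine charts on $K$, which are compatible because $d_{vw}+d_{wv}=-2$. Take one formal chart $\alpha\beta\gamma=t$ for each triangle, and glue these by the resulting monomial maps. The convex functions of the $A_v$ differ on overlaps by integral affine functions, so they define an ample line bundle. Algebraization gives (4).

Now assume $\chi(K)>0$.

**Choice of the pairs.** By [GHK2, Proposition 2.9], we can deform each pair so that there are marked points $b_{vw}\in D_{vw}$, not nodes, with
$$M|_{D_v}\cong\mathcal O_{D_v}\Big(\sum_w(M\cdot D_{vw})\,b_{vw}\Big)\quad\text{for all }M\in\operatorname{Pic}Y_v.\tag{6}$$

Transport $A_v$ to the new surface. By [GHK2, Lemmas 2.13 and 2.15], reflections in $(-2)$-curves disjoint from $D_v$ carry it to a big and nef class that vanishes only on such curves. Subtracting a suitable small combination of those curves makes it ample. These operations preserve its degrees on $D_v$. Rescale again so that all classes are integral.

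**The special fibre.** Identify $D_{vw}$ with $D_{wv}$, matching the nodes as prescribed by $K$ and matching the marked points. This gives a simple normal crossing surface $Y_0$ with dual complex $K$. By (6), the $A_v$ glue to an ample line bundle $L$.

We check that the line bundle $\mathcal T^1_{Y_0}$ on the double locus is trivial. Its restriction to a double curve $C=Y_v\cap Y_w$ with triple points $0,\infty$ is
$$N_{C/Y_v}\otimes N_{C/Y_w}\otimes\mathcal O_C(0+\infty).$$
Its fibre at a triple point is the tensor product of the tangent lines to the three double curves. Each of these lines has a distinguished vector $\partial/\partial z$, where $z$ is $0$ at this triple point, $\infty$ at the other, and $1$ at the marked point.

Apply (6) to $M=\mathcal O_{Y_v}(C)$, and take a rational section of $M|_{D_v}$ with the indicated divisor. On the chain $D_v-C$, it is a constant multiple of the tautological section times a function. This function is $1-1/z$ on the two end curves and $1$ on the others. Hence $N_{C/Y_v}$ has a rational section with divisor $d_{vw}b_{vw}$ that takes the distinguished value at both triple points. The same holds for $N_{C/Y_w}$.

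The product of these two sections with $(z-1)^2/z$ trivializes $\mathcal T^1_{Y_0}|_C$. Its value at each triple point is the product of the three distinguished vectors. So these trivializations glue.

**Smoothing.** By [KN, §§1–2], $Y_0$ therefore has a log structure of semistable type. The obstructions to extending $(Y_0,L)$ as a log smooth family over successive rings $\Lambda/t^m$ lie in $H^2(\mathcal A)$, where
$$0\to\mathcal O\to\mathcal A\to T_{\log}\to0$$
is the logarithmic Atiyah extension of $L$. We show that $H^2(\mathcal A)=0$.

Passing to an étale double cover if necessary, we may assume that $K$ is a sphere, so that $\omega_{Y_0}\cong\mathcal O$. By Serre duality it suffices to show that $H^0(\Omega^1_{\log})=0$ and that $c_1(L)\ne0$ in $H^1(\Omega^1_{\log})$. The second statement holds because $c_1(L)^2\in H^2(\omega_{Y_0})$ has nonzero trace $L^2$.

For the first, take a global logarithmic 1-form, and let $\mu(v,w)$ be the residue along $D_{vw}$ of its restriction to $Y_v$. Then $\mu$ is antisymmetric, and $\sum_w\mu(v,w)[D_{vw}]=0$ in $H^2(Y_v,\mathbb C)$. Intersecting with the $D_{vw}$ and with $A_v$ gives the equations (4). By Lemma 3.1, $\mu=0$. So the form is regular on each rational surface $Y_v$, and hence vanishes.

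We obtain a polarized formal family, locally of the form $\alpha\beta\gamma=t$. Its algebraization satisfies condition (4) of Theorem A. This completes the proof of the theorem. ∎

## 8. Proof of Corollary B

**(1)** Take a polarized Kulikov structure and a bad triple $\{v,u,u'\}$, with $v$ of valency 5. Suppose all three pairs were toric. Then $Y_u=Y_{u'}=\mathbb P^2$, so $D_{vu}^2=D_{vu'}^2=-3$.

A smooth complete toric surface with five rays is a blow-up of a Hirzebruch surface. Its self-intersection numbers are $(-1,-1,k-1,0,-k)$ for some $k\in\mathbb Z$, and at most one of these equals $-3$. This is a contradiction. So every bad triple contains a vertex of positive charge, and identity (2) gives the bound.

**(2)** In a triangle $abc$, insert a vertex $v$ joined to $a,b,c$. Then insert vertices in the same way in $vab$ and $vbc$. The three new vertices form a bad triple.

A triangulated sphere with $n-75\ge15$ vertices has at least 26 triangles. Performing this operation in 25 of them gives a sphere with $n$ vertices and 25 disjoint bad triples. By (1), its Stanley–Reisner scheme is not smoothable. For $n=90$ it is a union of 176 planes in $\mathbb P^{89}$.

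**(3)** We use a standard pattern-counting argument; compare [RW]. Let $\tau_n$ be the number of isomorphism classes of triangulated spheres with $n$ vertices, and $\sigma_n$ the number of smoothable ones. Tutte's enumeration [Tu] gives $\tau_n=(256/27)^{n+o(n)}$.

Call a vertex *special* if it is the 5-valent vertex of a bad triple. Choose one triple for each special vertex. Each chosen triple meets at most four others. So by (1), a smoothable sphere has at most 120 special vertices.

Take a smoothable sphere with $n$ vertices, and perform the operation of (2) in $k$ of its $2n-4$ triangles. Any new special vertex is an inserted vertex $v$ or a corner of a chosen triangle. So the result has at most $120+4k$ special vertices. The result, together with the subset of special vertices that were inserted, determines the original sphere and the chosen triangles. A sphere with $n$ vertices has at most $12n$ automorphisms. Hence
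$$\sigma_n\binom{2n-4}{k}\le12n\cdot2^{120+4k}\,\tau_{n+3k}.$$

Take $k=\lfloor10^{-5}n\rfloor$. The binomial coefficient is at least $10^{5k}$, so
$$\frac{\sigma_n}{\tau_n}\le\Big(16\,(256/27)^3\,10^{-5}\Big)^ke^{o(n)}\le 7^{-k}e^{o(n)}.$$

**(4)** At a vertex of valency $n\in\{3,4,5,6\}$, take a del Pezzo surface of degree $n$ with an anticanonical cycle of $n$ lines, and put $A_v=-K_{Y_v}$. Then $D_{vw}^2=-1$ and $A_v\cdot D_{vw}=1$ for all edges. This is a polarized Kulikov structure, so Theorem A applies. ∎
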